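\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\numberwithin{equation}{section}

\title[Driven tracers and random walks in the exclusion process]{Invariance principles for driven tracers and random walks in the symmetric exclusion process}
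\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a particle whose jump rates are an arbitrary local function of a symmetric exclusion process on $\Z^d$, $d\ge3$. The rates may be asymmetric and may vanish. The particle either walks on top of the exclusion process or takes part in it as a driven tracer. In both cases we prove a non-degenerate invariance principle at every density. In the first case, it holds for almost every realisation of the exclusion process. The proof combines negative dependence with a heat kernel bound in the degenerate environment formed by the particles already met.

\bigskip

\noindent \textsc{MSC 2020:} 60K35, 60K37, 60F17, 82C22.

\medskip

\noindent \textsc{Keywords:} exclusion process, driven tracer, dynamic random environment, heat kernel, strongly Rayleigh measure.
\end{abstract}
\maketitle

\section{Introduction}

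The symmetric exclusion process is a basic test case for random walks in dynamic random environments. It conserves the number of particles, so its correlations decay only like $t^{-d/2}$, and it does not mix uniformly over initial configurations. Walks in this environment are well understood when their jump rates are symmetric conductances. For such rates, possibly vanishing, Mourrat and Otto \cite{MO} obtained diffusive heat kernel bounds by adapting Nash's method. Biskup and Rodriguez \cite{BR} built on this work and on \cite{ACDS} to prove a quenched invariance principle. Symmetry is essential there, because it makes the law of the environment invariant for the process seen from the walker. This is already lost if the same walk is normalised to jump at constant speed. Such changes of parametrisation are singled out in \cite{BR} as one of the most challenging problems of the subject; see \cite{CS} for recent work on constant speed walks.

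Without an explicit invariant measure, general results require uniform mixing \cite{AHR,RV}. In dimension one, a walk on the exclusion process satisfies a central limit theorem when it outruns the particles \cite{ASV,HS,HKT}. If the environment is a Poisson cloud of independent particles, limit theorems hold at high density under a drift assumption \cite{BHSST}. The work closest to ours is that of Bethuelsen and V\"ollering \cite{BV}. They treat the Poisson cloud at every density, and obtain a law of large numbers for $d\ge5$ and an annealed invariance principle for $d\ge9$.

The same obstacle arises for a tagged particle. If it obeys the same rule as the other particles, then product measures are invariant and the invariance principle is classical \cite{KV,SVY}. If it alone feels an external force, it is called a \emph{driven tracer}. It then accumulates particles in front and leaves a wake behind, and its steady state is not explicit. The one-dimensional nearest-neighbour case was studied in \cite{LOV}, and the limit of weak force for $d\ge3$ in \cite{Lou}. We know of no central limit theorem for the driven tracer at a fixed force in any dimension $d\ge2$, nor for walks with general rates in dimensions three and four.

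\medskip

In this paper we treat both problems for all $d\ge3$. Let $X$ be a walker or a tracer whose jumps are bounded and whose jump rates are \emph{any} local functions of the configuration. We prove in Theorem~\ref{t:ip} that at every density there is a velocity $v$ such that
\begin{equation}\label{e:main}
\Big(\frac{X_{nt}-ntv}{\sqrt n}\Big)_{t\ge0}\ \text{ converges in law to a Brownian motion.}
\end{equation}
The limit is non-degenerate as soon as the possible jumps span $\R^d$. For the walker, we show in Theorem~\ref{t:quenched} that \eqref{e:main} then holds for almost every realisation of the exclusion process. We assume no reversibility, ellipticity or drift, and there is no small parameter. Dimensions $d\le2$ are not treated. There $t^{-d/2}$ is not integrable, and one does not expect \eqref{e:main} for all rates.

A walk with zero velocity in dimension three should meet again about $\sqrt t$ of the particles and holes that it met before time $t$. We therefore do not wait for them to leave. We show instead that they cannot be told apart from fresh ones.

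Starting from some time, we mark the particles and holes that $X$ meets, and reveal their later trajectories. The unmarked ones then diffuse with conductances that vanish on every edge touching a mark. These are the conductances of the example in \cite[Section~5]{MO}, except that the obstacles are created by $X$ and displace what they run into. In Section~\ref{s:heat} we prove a heat kernel bound in this environment. In Section~\ref{s:good} we observe that the conditional law of the unmarked configuration is strongly Rayleigh in the sense of \cite{BBL}. Its third cumulants are then controlled by its covariances, so the estimates for the first two moments close. In Section~\ref{s:memory} we deduce that $X$ forgets its past at a polynomial rate, in total variation. The invariance principles are proved in Sections~\ref{s:ip} and~\ref{s:quenched}.

\subsection{Notation}
We fix $d\ge3$ and a density $\rho\in(0,1)$. We write $\|\cdot\|_p$ for the $\ell^p$ norm of a function on sites, edges or pairs of sites, and $\|\cdot\|_{L^q}$ for the norm of a random variable. The semigroup of the discrete Laplacian is $P_t=e^{t\Delta}$. Distances between laws are total variation distances. The constants $c,C$, and those implicit in $\lesssim$, depend only on $d$, $\rho$, the jump rates, and the exponents $q$ and $\eps$ when these appear.

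\section{Heat kernel among marked particles}\label{s:heat}

Let $W=\{-r_0,\ldots,r_0\}^d$ with $r_0\ge1$. For $z\in W\setminus\{0\}$, let $c_z:\{0,1\}^W\to[0,\infty)$ be an arbitrary function. For a pair of sites $e$, let $\eta^e$ be the configuration $\eta\in\{0,1\}^{\Z^d}$ with its values at these two sites exchanged.

\begin{defi}
The \emph{walker} is the first component of the Markov process $(X_t,\eta_t)$ whose generator maps $F$ to
$$
\sum_{e}\big(F(x,\eta^e)-F(x,\eta)\big)+\sum_z c_z(\eta(x+\cdot))\big(F(x+z,\eta)-F(x,\eta)\big),
$$
where $e$ ranges over nearest-neighbour edges. For the \emph{tracer}, we require $\eta(x)=1$ and use instead
$$
\sum_{e\not\ni x}\big(F(x,\eta^e)-F(x,\eta)\big)+\sum_z c_z(\eta(x+\cdot))\big(F(x+z,\eta^{\{x,x+z\}})-F(x,\eta)\big).
$$
The \emph{equilibrium start} is $X_0=0$, with $\eta_0$ a product of Bernoulli$(\rho)$ variables, conditioned on $\eta_0(0)=1$ for the tracer. A jump $z$ is \emph{allowed} if $\E[c_z(\eta_0)]>0$ for this $\eta_0$.
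\end{defi}

The usual driven tracer has $c_z(\eta)=p(z)(1-\eta(z))$, with $p$ not symmetric. Up to and including Section~\ref{s:ip}, we treat the two models together.

We use the following construction. Each site carries a \emph{token} with value $0$ or $1$. Each edge carries a Poisson clock of rate one, and the tokens at its endpoints are exchanged when it rings. The clocks adjacent to the tracer are switched off. \emph{Alarms} occur according to an independent Poisson process of rate $\lambda=1+\sum_z\max c_z$. At an alarm, $X$ \emph{reads} the tokens in $X+W$ one at a time, in a fixed order. It then jumps by $z$ with probability $c_z/\lambda$, and stays put with the remaining probability.

Finitely many tokens are \emph{marked} at time $0$, always including that of the tracer. Every token becomes marked when it is read. Let $K_t$ be the set of sites with a marked token. The \emph{record} consists of the alarms, the values read, the jumps of $X$, and the rings of edges having a marked endpoint. It generates a filtration $(\cR_t)$.

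\begin{defi}
For $f$ vanishing on $K_s$, we let $f_t=U_{s,t}f$ be the solution, started from $f$ at time $s$, of
$$
\partial_tf_t(y)=\sum_{y'\sim y}a_t(\{y,y'\})\big(f_t(y')-f_t(y)\big),\qquad a_t(e)=\1_{e\cap K_t=\emptyset},
$$
subject to two further rules. When an edge with a marked endpoint rings, the values of $f_t$ at its endpoints are exchanged. When a site is read, the value there is set to $0$.
\end{defi}

The operator $U_{s,t}$ is a function of the record. It preserves positivity and is a contraction in every $\ell^p$. We write $\sup U_{s,t}$ for the supremum of its kernel, and set $C_0=2\lambda|W|$.

\begin{thm}[Heat kernel upper bound]\label{t:heat}
For every $L\ge1$ and every initial condition with $|K_0|\le C_0L$,
$$
\P\big[\sup U_{0,L}>L^{-7/5}\big]\lesssim L^{-1}.
$$
\end{thm}

\begin{rem}
What matters is that the exponent $7/5$ lies between $1$ and $d/2$. As in \cite{MO}, we use Nash's energy method, and compensate for the degeneracy of $a_t$ by letting some time pass.
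\end{rem}

We first check that marks do not accumulate.

\begin{lem}\label{l:sparse}
For every cube $Q$ of side $r\ge1$ and every $t>0$,
$$
\E\big[2^{|K_t\cap Q|}\big]\le\exp\big(Cr^2+C|K_0|\,r^dt^{-d/2}\big).
$$
\end{lem}

\begin{proof}
Let $h_s=P_{t-s}\1_Q$ and $Z_s=\prod_{y\in K_s}(1+h_s(y))$. If all clocks were on and there were no alarms, the drift of $Z_s$ would be
$$
-Z_s\sum_{\substack{\{y,y'\}\subseteq K_s\\ y\sim y'}}\frac{(h_s(y)-h_s(y'))^2}{(1+h_s(y))(1+h_s(y'))}\le0.
$$
Alarms and suppressed rings occur at a bounded rate, and each affects a bounded number of factors. The true drift is therefore at most $C\|h_s\|_\infty Z_s$. Since $\|h_s\|_\infty\lesssim1\wedge r^d(t-s)^{-d/2}$ and $d\ge3$, we have $\int_0^t\|h_s\|_\infty\,ds\lesssim r^2$. We conclude by Gronwall's lemma, since $Z_0\le\exp(|K_0|\,\|h_0\|_\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:heat}]
We may assume that $L$ is large. We partition $\Z^d$ into cubes $(Q_j)_{j\in\Z^d}$ of side $r=\lceil\sqrt{\log L}\rceil$.

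\medskip

\noindent\emph{Step 1.} Let $\Lambda$ be the set of sites within distance $L^2$ of $K_0\cup\{X_0\}$. Marks are created at a bounded rate, and $X$ and each token make bounded jumps at a bounded rate. With probability at least $1-C/L$, we thus have $K_t\subseteq\Lambda$ for all $t\le L$. For $t\in[L/2,L]$, Lemma~\ref{l:sparse} gives $\P[Q_j\subseteq K_t]\lesssim e^{Cr^2}2^{-r^d}$, which decays faster than any power of $L$. Let $G_t$ be the event that every cube contains an unmarked site at every integer time in $[L/2,t]$. A union bound over the cubes meeting $\Lambda$ gives $\P[G_L]\ge1-C/L$.

\medskip

\noindent\emph{Step 2.} Let $x\notin K_0$, $f_t=U_{0,t}\1_x$, $q\ge2$ and $\alpha=\frac2{3(q-1)}$. We show that for every integer $t\ge L/2$, on the event $G_t$,
\begin{equation}\label{e:dissip}
\E\big[\|f_{t+1}\|_q^q\,\big|\,\cR_t\big]\le\|f_t\|_q^q-e^{-Cr\log r}\,\|f_t\|_q^{q(1+\alpha)}.
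\end{equation}
Let $y_j$ maximise $f_t$ over the unmarked sites of $Q_j$, and let $F(j)=f_t(y_j)$. The Sobolev inequality $\|g\|_6\lesssim\|\nabla g\|_2$ holds on $\Z^d$ for $d\ge3$. Together with H\"older's inequality and $\|F\|_1\le1$, it gives
\begin{equation}\label{e:nash}
\|\nabla F^{q/2}\|_2^2\gtrsim\|F\|_{3q}^q\ge\|F\|_q^{q(1+\alpha)}\ge\big(r^{-d}\|f_t\|_q^q\big)^{1+\alpha}.
\end{equation}
The edges of $\Z^d$ split into $2d$ matchings. We select one that carries at least a fraction $1/(2d)$ of $\|\nabla F^{q/2}\|_2^2$. For each $\{j,j'\}$ in it, we choose a self-avoiding path of length at most $Cr$ from $y_j$ to $y_{j'}$ inside $Q_j\cup Q_{j'}$, avoiding the tracer if there is one. Let $e$ be its last edge, and let $E_{jj'}$ be the following event:
\begin{itemize}
\item there is no alarm in $[t,t+1]$;
\item during $[t,t+\frac12]$, the token at $y_j$ follows the path up to its last site but one, making no other move, and the token at $y_{j'}$ does not move;
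\item during $[t+\frac12,t+1]$, no edge sharing exactly one endpoint with $e$ rings.
\end{itemize}
Its conditional probability is at least $e^{-Cr\log r}$.

When there is no alarm in $[t,t+1]$, the function $f_{t+1}$ is the conditional expectation, given $\cR_{t+1}$, of $f_t$ transported by the tokens. Now reveal in addition all rings in $[t,t+1]$, except those during $[t+\frac12,t+1]$ of the edges $e$ whose event $E_{jj'}$ occurs. The omitted rings are not part of the record, and none of the events depends on them. Given this larger $\sigma$-algebra, the transport is a fixed permutation, followed by an exchange across each such $e$ with probability $\vartheta=(1-\exp(-1))/2$. For $a,b\ge0$,
$$
a^q+b^q-\big((1-\vartheta)a+\vartheta b\big)^q-\big(\vartheta a+(1-\vartheta)b\big)^q\gtrsim(a^{q/2}-b^{q/2})^2.
$$
By Jensen's inequality, we obtain
$$
\|f_{t+1}\|_q^q\le\|f_t\|_q^q-c\sum_{\{j,j'\}}\1_{E_{jj'}}\big(F^{q/2}(j)-F^{q/2}(j')\big)^2.
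$$
This also holds when there is an alarm, since $U_{t,t+1}$ is a contraction. With \eqref{e:nash}, it proves \eqref{e:dissip}.

\medskip

\noindent\emph{Step 3.} By Jensen's inequality again, $u_t=\E[\1_{G_t}\|f_t\|_q^q]$ satisfies $u_{t+1}\le u_t-L^{-o(1)}u_t^{1+\alpha}$. Hence $u_{\lfloor L\rfloor}\le L^{-3(q-1)/2+o(1)}$, and
$$
\P\big[G_L,\ \|f_L\|_\infty>L^{-7/5}\big]\le L^{3/2-q/10+o(1)}.
$$
For $q$ large, we can sum this over the $O(L^{2d+1})$ sites $x$ within distance $L^2$ of $\Lambda$. A simple random walk from any other $x$ comes next to $\Lambda$ before time $L$ with probability at most $e^{-L}$. If the marks stay in $\Lambda$, then $f_L\le P_L\1_x+e^{-L}\lesssim L^{-3/2}$ for all such $x$.
\end{proof}

\section{The conditional law of the environment}\label{s:good}

The facts on strongly Rayleigh measures used below are gathered in the appendix.

\begin{defi}
A \emph{state} $\s=(x,K,\zeta,\pi)$ consists of a position $x$, a finite set $K$ of marked sites, their values $\zeta\in\{0,1\}^K$, and a strongly Rayleigh law $\pi$ for the values off $K$. For the tracer, $x\in K$ and $\zeta(x)=1$. We write $\s^\circ$ for the state obtained by replacing $\pi$ with the product Bernoulli$(\rho)$ law. A state is \emph{plain} if it has no marks other than that of the tracer. \emph{Erasing the marks} turns any state into a plain one, in which the former marked sites are deterministic coordinates of $\pi$.

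For distinct $y,y'\notin K$, we set
$$
m(y)=\E_\pi[\eta(y)-\rho],\qquad M(y,y')=\E_\pi\big[(\eta(y)-\rho)(\eta(y')-\rho)\big],
$$
and $\Gamma(y,y')=m(y)m(y')-M(y,y')\ge0$. These functions are extended by $0$. The state is \emph{$L$-good} if
$$
|K|\le C_0L,\qquad\|m\|_2\le L^{1/20},\qquad\|m\|_\infty^2\le L^{-5/4},\qquad\|M\|_\infty\le L^{-5/4}.
$$
\end{defi}

Start the process from a state, and let $\pi_t$ be the conditional law of $\eta_t$ off $K_t$ given $\cR_t$. It evolves by three rules. Between events of the record, it follows the exclusion dynamics on the edges with no marked endpoint. When a marked and an unmarked token are exchanged, a coordinate is relabelled. When an unmarked site is read, $\pi_t$ is conditioned on the value found, and that coordinate is removed. To see this, drive the edges with and without a marked endpoint by two independent families of clocks. The record depends on the second family, and on the unmarked initial values, only through the values read. The rules then follow from Bayes' formula.

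By Proposition~\ref{p:SR}, $\pi_t$ remains strongly Rayleigh. We obtain a Markov process on states, which we call the \emph{marked filter}.

\begin{thm}[Good states look like equilibrium]\label{t:good}
Let $L\ge1$ and let $\s$ be $L$-good.
\begin{enumerate}
\item For each $t\ge L$, the marked filter started from $\s$ is $(L+t)$-good at time $t$ with probability at least $1-CL^{-1/8}$.
\item The laws of the record on $[0,\infty)$, started from $\s$ and from $\s^\circ$, are at distance at most $CL^{-1/8}$.
\end{enumerate}
\end{thm}

We begin with the evolution of $m$ and $M$. Suppose that an unmarked site $z$ is read and shows the value $a$. Let $p=\rho+m(z)$ and $\chi=(a-p)/(p(1-p))$, with $\chi=0$ if $p\in\{0,1\}$. Given the past, $\chi$ has mean zero. Conditioning multiplies $\pi$ by $1+\chi(\eta(z)-p)$. On the remaining sites, $m$ and $M$ therefore receive the increments
\begin{equation}\label{e:update}
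\begin{split}
I(y)&=-\chi\,\Gamma(z,y),\\
I^{(2)}(y,y')&=\chi\big(\kappa(z,y,y')-m(y)\Gamma(z,y')-m(y')\Gamma(z,y)\big),
\end{split}
\end{equation}
where $\kappa$ is the joint third cumulant. By \eqref{e:SR}, we always have $\|I\|_1\le1$. Apart from these increments, $m$ is transported by $U_{s,t}$. Similarly, $M$ is transported by the operator $U^{(2)}_{s,t}$ which follows a pair of unmarked tokens in place of a single one. This operator too preserves positivity and is a contraction in every $\ell^p$.

The next lemma uses the argument of Liggett's comparison inequality \cite[Proposition~VIII.1.7]{Lig}.

\begin{lem}\label{l:smooth}
Both $\|U_{0,t}m_0\|_\infty^2$ and $\|U^{(2)}_{0,t}M_0\|_\infty$ are at most $(1+\|m_0\|_2^2)\sup U_{0,t}$.
\end{lem}

\begin{proof}
The rows of $U_{0,t}$ have squared $\ell^2$ norm at most $\sup U_{0,t}$, which gives the first bound. By \eqref{e:SR}, the row sums of $\Gamma_0$ are at most $1/4$. Hence $A=|m_0|\otimes|m_0|+\Gamma_0+\frac14\mathrm{Id}$ is positive semi-definite, with operator norm at most $1+\|m_0\|_2^2$. Moreover, $|M_0|\le A$ entrywise. Let $A_t=U_{0,t}AU_{0,t}^*$. Off the diagonal, $A_t$ solves the equation defining $U^{(2)}$ with the source term
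$$
\1_{y\sim y'}\big(A_t(y,y)+A_t(y',y')-2A_t(y,y')\big)\ge0.
$$
Thus $|U^{(2)}_{0,t}M_0|\le A_t$ entrywise, and the second bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:good}]
We may assume that $L$ is large.

\medskip

\noindent\emph{Step 1.} We prove (1) for $t\in[L,3L]$. Let $\delta=L^{-5/4}$, and write
$$
m_u=U_{0,u}m_0+w_u,\qquad M_u=U^{(2)}_{0,u}M_0+w^{(2)}_u.
$$
The norms of $w$ and $w^{(2)}$ can increase only at readings. We stop after $\lfloor C_0t\rfloor$ readings, or after the first reading that violates one of the bounds
\begin{equation}\label{e:stop}
\|w\|_2\le1,\qquad\|w\|_{60}\le\sqrt\delta/10,\qquad\|w^{(2)}\|_{60}\le\delta/10.
\end{equation}
Until then, $\|m\|_\infty\le2\sqrt\delta$, $\|\Gamma\|_\infty\le3\delta$ and $|\chi|\lesssim1$. By \eqref{e:update} and \eqref{e:SR},
$$
\|I\|_\infty\lesssim\delta,\quad\|I\|_1\le1,\quad\|I^{(2)}\|_\infty\lesssim\delta^{3/2},\quad\|I^{(2)}\|_2^2\lesssim\delta(1+\|m\|_2^2)\lesssim1.
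$$
By interpolation,
$$
\|I\|_2^2\lesssim\delta,\qquad\|I\|_{60}^2\lesssim\delta^{2-1/30},\qquad\|I^{(2)}\|_{60}^2\lesssim\delta^{3-1/10}.
$$
For $q\ge2$, a fixed $f$ and a centred random $J$, Taylor's formula gives $\E\|f+J\|_q^2\le\|f\|_q^2+(q-1)\E\|J\|_q^2$. From one reading to the next, the square of each norm in \eqref{e:stop} thus increases in conditional mean by at most a constant times the corresponding bound above. By the maximal inequality for non-negative supermartingales, the probability that \eqref{e:stop} is violated within $\lfloor C_0t\rfloor$ readings is at most
$$
CL\big(\delta+\delta^{1-1/30}+\delta^{1-1/10}\big)\lesssim L^{-1/8}.
$$
With probability at least $1-e^{-cL}$, there are fewer than $\lfloor C_0t\rfloor$ readings by time $t$. By Theorem~\ref{t:heat} and Lemma~\ref{l:smooth}, with probability at least $1-C/L$,
$$
\|U_{0,t}m_0\|_\infty^2+\|U^{(2)}_{0,t}M_0\|_\infty\lesssim L^{1/10-7/5}=o(\delta).
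$$
Since $(L+t)^{-5/4}\ge\delta/6$ and $L^{1/20}+1\le(2L)^{1/20}$, the state at time $t$ is $(L+t)$-good on the intersection of these events.

\medskip

\noindent\emph{Step 2.} We compare the records on $[0,t]$, for the same $t$. Started from $\s^\circ$, each unmarked site that is read shows an independent Bernoulli$(\rho)$ value. Started from $\s$, the conditional law of this value is Bernoulli$(\rho+m(z))$. All other transitions of the record have the same conditional law in the two cases. Consider the intermediate law that uses $\rho+m(z)$ until we stop, and $\rho$ afterwards. By Step~1, it is within $CL^{-1/8}$ of the law started from $\s$. Its relative entropy with respect to the law started from $\s^\circ$ is at most $CL\delta=CL^{-1/4}$. By Pinsker's inequality, the two laws on $[0,t]$ are at distance $O(L^{-1/8})$.

\medskip

\noindent\emph{Step 3.} For general $t\ge L$, choose levels $L=L_0<\cdots<L_k=L+t$ with consecutive ratios in $[2,4]$, and apply Step~1 at each level. The errors form a geometric series, which proves (1). The filter started from $\s^\circ$ always has a product Bernoulli$(\rho)$ law. Thus (2) follows by coupling the records successively at the levels $2^iL$, using Steps~1 and~2.
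\end{proof}

\begin{rem}\label{r:pause}
Call a time interval with no alarm a \emph{pause}. The heat kernels of $\Z^d$ and of $\Z^d\setminus\{0\}$ are $O(t^{-d/2})$, by Nash's inequality. By Lemma~\ref{l:smooth}, for $L$ large, a plain state with $\|m\|_2\le L^{1/20}$ becomes $L$-good after a pause of length at least $L$. Moreover, as $L\to\infty$, the law of $\eta(x+\cdot)$ on $W$ in an $L$-good plain state converges uniformly to its law under the equilibrium start. Indeed, by \eqref{e:update} and \eqref{e:SR}, $\|m\|_\infty^2$ and $\|M\|_\infty$ remain $O(L^{-5/4})$ during $|W|$ readings. The use of stretches during which the walk ignores the environment goes back to \cite{CZ}.
\end{rem}

\section{Loss of memory}\label{s:memory}

Let $\cS(A,N)$ be the set of plain states for which $m=m'+m''$, with $\|m'\|_2\le A$ and $\|m''\|_1\le N$.

\begin{thm}[Polynomial loss of memory]\label{t:mix}
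There exist $c>0$ and a law $\ov\P$ on paths with stationary increments such that the following holds. For every $T\ge1$ and every initial state in $\cS(1,T^{1/6})$, the law of $(X_{T+u}-X_T)_{u\ge0}$ is within $CT^{-c}$ of $\ov\P$.
\end{thm}

The \emph{plain filter} is obtained by erasing the marks after each alarm. It gives the conditional law of $\eta_t$ given the $\sigma$-algebra $\cO_t$ generated by the alarms, the values read and the jumps of $X$ up to time $t$. We first show that it stays close to equilibrium in $\ell^2$. For $b\ge0$, let
$$
H_t(b)=(1+b)^{-1/4}+\sum_{\text{alarms }u\le t-b}(1+t-u)^{-5/4}.
$$

\begin{lem}\label{l:apriori}
For $t,b\ge0$, the plain filter satisfies $m_t=P_tm_0+g+g'$, where for every $q\ge2$,
$$
\E\big[\|g\|_2^q\,\big|\,\text{alarms}\big]^{1/q}\lesssim H_t(b),\qquad\|g'\|_1\lesssim b+\#\{\text{alarms in }(t-b,t]\}.
$$
In particular, let the initial state be in $\cS(A,N_0)$, and let $N\ge1$ and $t>0$. Except with probability $O(N^{-q})$, the state at time $t$ is in
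\begin{equation}\label{e:apriori}
\cS\big(A+CN_0t^{-3/4}+N^{-1/8},\,N\big).
\end{equation}
\end{lem}

\begin{proof}
The function $m_t$ solves $\partial_tm=\Delta m$ with two kinds of sources. First, each reading adds a martingale increment, whose $\ell^1$ norm is at most $2$ when the site read is included. These remain martingale increments when we condition on all alarm times. Second, for the tracer, the switched-off clocks contribute a source at every time, and each jump exchanges two values of $m$. Sources of the second kind are bounded, are supported in a translate of $W$, and have sum zero.

After a time $a$, the $\ell^2$ norm of a source of the first kind is $O((1+a)^{-3/4})$. That of a source of the second kind is $O((1+a)^{-5/4})$. In Duhamel's formula, let $g$ collect the sources up to time $t-b$, and $g'$ the others. The bound on $g'$ is clear. For $g$, we use the triangle inequality for the second kind. For the first kind we use Burkholder's inequality in $\ell^2$, noting that $\sum_{u\le t-b}(1+t-u)^{-3/2}\le H_t(b)^2$.

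Finally, $\|H_t(b)\|_{L^q}\lesssim(1+b)^{-1/4}$ for all $q$. Taking $b$ to be a small multiple of $N$ gives \eqref{e:apriori}.
\end{proof}

\begin{rem}\label{r:pattern}
Fix $h$ such that $H_t(0)\le h$ with probability at least $1/2$ when the alarms are extended to all negative times. Consider any pattern of alarms on a bounded interval that has positive probability. Let $\tau$ be the first integer time after $s$ such that $H_\tau(0)\le h$ and the pattern occurs right after $\tau$. By ergodicity, $\tau-s$ is tight, uniformly in $s$. The end of the pattern is a stopping time. Since $\tau$ is a function of the alarms, Lemma~\ref{l:apriori} gives $\E\|m_\tau-P_\tau m_0\|_2\le C$, with $C$ independent of the pattern.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{t:mix}]
We say that two states are \emph{$L$-matched} if both are $L$-good and their triples $(x,K,\zeta)$ are translates of each other. By Theorem~\ref{t:good}, the laws of $(X_u-X_0)_{u\ge0}$ started from them are within $CL^{-1/8}$. Moreover, for $t\ge L$, their marked filters can be coupled so as to be $(L+t)$-matched at time $t$, except with probability $CL^{-1/8}$.

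A \emph{run} is the evolution of a state through finitely many stages, each of which follows the marked or the plain filter. Marks may be erased between stages. To couple two runs, we sample the two records of each stage with their correct laws given the previous stages. The choice of the next stage may depend on both runs. For a run of duration $T$, the law of $(X_T,\eta_T)$ is the average of the laws described by the final state. In a run, $m$ is modified only by contractions of $\ell^1$ and $\ell^2$, and by additions whose total $\ell^1$ norm is at most twice the number of readings. After erasing the final marks, a run with $n$ readings therefore maps
\begin{equation}\label{e:book}
\cS(A,N)\quad\text{into}\quad\cS(A,N+2n),\qquad\text{for all }A,N.
\end{equation}

Let $T_0$ be large, define $\gamma$ by $T_0^\gamma=4$, and set $T_{k+1}=T_k^{3/2}$ and $A_k=1+2^{-k}$. We prove the following statement by induction.
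\begin{itemize}
\item[$(\mathrm H_k)$] From any two states in $\cS(A_k,T_k^{1/4})$, there are coupled runs of duration $T_k$ whose final states are $L$-matched for some $L\in[T_k/2,T_k]$, except with probability at most $T_k^{-\gamma}$.
\end{itemize}

\noindent\emph{Step 1.} We prove $(\mathrm H_0)$. Run the two plain filters with the same alarms. Apply Remark~\ref{r:pattern} with $s=T_0/4$, the pattern being a pause of length $L$. For both filters $\E\|m_\tau\|_2\le C$. By Remark~\ref{r:pause}, they are $L$-matched at time $\tau+L$, except with probability $CL^{-1/20}$. If so, and if $\tau\le T_0/3$, we continue with coupled marked filters until time $T_0$. The states are then $(T_0-\tau)$-matched, except with probability $CL^{-1/8}$. In all other cases we keep the plain filters. Taking $L$ large and then $T_0$ large, the total probability of failure is at most $1/4=T_0^{-\gamma}$.

\medskip

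\noindent\emph{Step 2.} Assume $(\mathrm H_k)$, write $T=T_k$, and start from two states in $\cS(A_{k+1},T^{3/8})$. We make two attempts at matching them.

First run the plain filters for a time $T$. If $T_0$ is large, \eqref{e:apriori} shows that both states are then in $\cS(A_k,T^{1/4})$, except with probability $C/T$. Apply $(\mathrm H_k)$.

If this attempt fails, erase the marks. By \eqref{e:book}, outside an event of probability $C/T$, both states are in $\cS(A_{k+1},CT)$. Run the plain filters for a time $T^{7/5}$. Since $T\,(T^{7/5})^{-3/4}=T^{-1/20}$, both states are again in $\cS(A_k,T^{1/4})$, except with probability $C/T$. Apply $(\mathrm H_k)$ once more.

After a successful attempt, continue with coupled marked filters until time $T^{3/2}$. The resulting level lies in $[T^{3/2}/2,T^{3/2}]$. In all other cases, finish with the plain filters. The probability of failure is at most $T^{-2\gamma}+CT^{-1/8}$. For $T_0$ large we have $\gamma\le1/16$, and $T^{-\gamma/2}\le1/2$ by the choice of $\gamma$. This probability is thus at most $T^{-3\gamma/2}$, which proves $(\mathrm H_{k+1})$.

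\medskip

\noindent\emph{Step 3.} If $T_k\le T<T_{k+1}$, then $T^{1/6}\le T_k^{1/4}$. By $(\mathrm H_k)$, the laws of the increments after time $T$, started from any two states in $\cS(1,T^{1/6})$, are within $CT^{-c}$. Let $\nu_T$ be this law for the equilibrium start. Conditioning on $\cO_t$ and using \eqref{e:apriori}, we see that $\nu_{t+T}$ is within $CT^{-c}$ of $\nu_T$, for all $t\ge0$. Hence $\nu_T$ converges in total variation. Its limit $\ov\P$ has the required properties.
\end{proof}

\section{The invariance principle}\label{s:ip}

\begin{thm}[Invariance principle]\label{t:ip}
Consider the walker or the tracer, with the equilibrium start. There exist $v\in\R^d$ and a matrix $\Sigma$ such that the following holds.
\begin{enumerate}
\item For all $q\ge2$ and $t\ge1$, we have $\|X_t-tv\|_{L^q}\lesssim\sqrt t$.
\item The process $(n^{-1/2}(X_{nt}-ntv))_{t\ge0}$ converges in law, in the Skorokhod topology, to a Brownian motion with covariance $\Sigma$.
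\item For $\theta\in\R^d$, we have $\theta\cdot\Sigma\theta>0$ if and only if $\theta\cdot z\ne0$ for some allowed jump $z$.
\end{enumerate}
\end{thm}

For later use, we prove the estimates uniformly over \emph{regular} initial states, by which we mean plain states with $\|m\|_2\le1/2$. For these, \eqref{e:apriori} and Theorem~\ref{t:mix} give the following property.
\begin{itemize}
\item[(M)] For all $t\ge0$ and $T\ge1$, outside an event $E_{t,T}\in\cO_t$ whose probability is $O(T^{-q})$ for every $q$, the law of $(X_{t+T+u}-X_{t+T})_{u\ge0}$ given $\cO_t$ is within $CT^{-c}$ of $\ov\P$.
\end{itemize}
Displacements are bounded by a constant times the number of alarms. In particular, as $t\to\infty$, the moments of the increments after time $t$ converge to those under $\ov\P$. We set $v=\ov\E[X_1]$ and $Y_t=X_t-tv$, so that $\ov\E[Y_t]=0$.

\begin{proof}[Proof of Theorem~\ref{t:ip}]
\emph{Step 1.} We prove (1). For $n\ge1$, let
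$$
\sigma(n)=\sup_t\|Y_{t+n}-Y_t\|_{L^q},\qquad\beta(n)=\sup_t\big\|\E[Y_{t+n}-Y_t\,|\,\cO_t]\big\|_{L^q}.
$$
Let $\theta$ be a unit vector and $Z=\theta\cdot(Y_{t+T+n}-Y_{t+T})$. By (M), a coupling and the Cauchy--Schwarz inequality,
\begin{equation}\label{e:cond}
\big|\E[Z\,|\,\cO_t]\big|\lesssim T^{-c}\Big(\E[Z^2\,|\,\cO_t]^{1/2}+\ov\E[(\theta\cdot Y_n)^2]^{1/2}\Big)+n\1_{E_{t,T}}.
\end{equation}
Shifting an increment by a time $T$ changes it by $O(T)$ in $L^q$. With $T=n^{1/4}$, we obtain $\beta(n)\lesssim n^{1/4}+n^{-c}\sigma(n)$.

We next use a dyadic martingale decomposition, as in \cite{PUW}. For a dyadic subinterval $J$ of $J_0=[t,t+2^k]$, let $Y_J$ be the increment over $J$, let $\mu_J=\E[Y_J\,|\,\cO_{\min J}]$, and let $J^\pm$ be the halves of $J$. Then
$$
Y_{J_0}=\mu_{J_0}+\sum_{|J|\ge2}(\mu_{J^-}+\mu_{J^+}-\mu_J)+\sum_{|J|=1}(Y_J-\mu_J).
$$
The terms with a given length $|J|$ are martingale differences. Those with $|J|=2^{j+1}$ have $L^q$ norm at most $4\beta(2^j)$, and $\|\mu_{J_0}\|_{L^q}\le2\beta(2^{k-1})$. By Burkholder's inequality,
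$$
2^{-k/2}\sigma(2^k)\lesssim1+\sum_{j<k}2^{-j/2}\beta(2^j)\lesssim1+\sum_{j<k}2^{-cj}\,2^{-j/2}\sigma(2^j).
$$
The discrete Gronwall lemma gives $\sigma(2^k)\lesssim2^{k/2}$. By dyadic chaining with $q>2$, for all $t\ge0$ and $n\ge1$,
\begin{equation}\label{e:moments}
\Big\|\sup_{u\le n}|Y_{t+u}-Y_t|\Big\|_{L^q}\lesssim\sqrt n,\qquad\beta(n)\lesssim n^{1/2-c}.
\end{equation}

\noindent\emph{Step 2.} We prove (2). Let $V(n)=\ov\E[Y_n\otimes Y_n]$. By \eqref{e:moments},
$$
|V(n+n')-V(n)-V(n')|\lesssim(n+n')^{1-c}\qquad(n,n'\ge1).
$$
Hence $2^{-k}V(2^k)$ converges at a geometric rate to a matrix $\Sigma$. A binary expansion of $n$ gives
\begin{equation}\label{e:var}
|V(n)-n\Sigma|\lesssim n^{1-c}.
\end{equation}
Tightness, with continuous limit points, follows from \eqref{e:moments}.

Split $[0,n]$ into $k$ equal intervals, with $k$ fixed, and remove the first $n^{1/4}$ units of time from each. By (M), the $k$ remaining increments of $Y$ are within $o(1)$ of independent increments under $\ov\P$. Once divided by $\sqrt n$, they have covariance $\Sigma/k+o(1)$ and fourth moment $O(k^{-2})$. Letting $n$ and then $k$ tend to infinity, Lyapunov's theorem shows that $Y_n/\sqrt n$ converges to the centred Gaussian law with covariance $\Sigma$. The same argument, applied to several consecutive intervals at once, identifies the finite-dimensional distributions.

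\medskip

\noindent\emph{Step 3.} In (3), the condition is clearly necessary. Assume from now on that it holds, with $|\theta|=1$. Let $\mathsf Q(n,D)$ be the supremum of $\ov\P[\theta\cdot X_n\in J]$ over intervals $J$ of length $D$. We show that for each $D$ there is an $n$ with $\mathsf Q(n,D)\le1/2$.

Apply Remark~\ref{r:pattern} with the following pattern. Among $2k+1$ consecutive intervals of length $L$, the odd-numbered ones contain no alarm, and the even-numbered ones contain exactly one. These $k$ alarms increase $\|m\|_2$ by at most $Ck$. By Remark~\ref{r:pause}, with probability tending to one as $L\to\infty$, the state is $L$-good just before each of them and at the end of the pattern.

Condition on the alarms up to the end of the pattern, and on the observations up to its beginning. By Remark~\ref{r:pause} and Theorem~\ref{t:good}, the $k$ jumps and the subsequent increments of $X$ are independent, up to an error that vanishes as $L\to\infty$. In the limit, each jump equals $z$ with probability $\E[c_z(\eta_0)]/\lambda$, and equals $0$ with positive probability. Its scalar product with $\theta$ is thus not constant. For $k$ large, the sum of $k$ such variables falls in any given interval of length $D$ with probability at most $1/4$.

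We choose $k$, then $L$, and then $n$ so large that the pattern ends before time $s+n$ with probability close to one. Letting $s\to\infty$ proves the claim.

\medskip

\noindent\emph{Step 4.} We conclude the proof of (3). By the Kolmogorov--Rogozin inequality \cite[Chapter~2]{Pet}, there is an absolute integer $k\ge2$ with the following property. If a law gives mass at most $1/2$ to every interval of length $D$, then its $k$-th convolution power gives mass at most $1/8$ to every interval of length $4D$.

Consider $k$ time intervals of length $n$, each preceded by a gap of length $T$. By (M), we can fix $T$ so that the $k$ increments are within $1/8$ of independent increments under $\ov\P$, for all $n$. For $D$ larger than some $D_0$, the total displacement during the gaps exceeds $D$ with probability at most $1/8$. Hence
$$
\mathsf Q(n,D)\le1/2\quad\Longrightarrow\quad\mathsf Q(k(n+T),2D)\le1/2\qquad(D\ge D_0).
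$$
Starting from Step~3 and iterating, we find $\eps\in(0,1/4)$ and arbitrarily large $n$ such that
\begin{equation}\label{e:spread}
\omega(n):=\big(\theta\cdot V(n)\theta/n\big)^{1/2}\ge n^{2\eps-1/2}.
\end{equation}
Now use \eqref{e:cond} with $T=n^\eps$ to bound the covariance of $Z$ and $\theta\cdot(Y_t-Y_{t-n})$, and let $t\to\infty$. This gives, for all $n\ge1$,
$$
\omega(2n)\ge(1-Cn^{-c\eps})\,\omega(n)-Cn^{\eps-1/2}.
$$
Iterating from a large $n$ satisfying \eqref{e:spread}, we obtain $(\theta\cdot\Sigma\theta)^{1/2}\ge\frac12n^{2\eps-1/2}-Cn^{\eps-1/2}>0$.
\end{proof}

\section{The quenched invariance principle}\label{s:quenched}

The walker does not influence the exclusion process, so it makes sense to freeze the latter.

\begin{thm}[Quenched invariance principle]\label{t:quenched}
Consider the walker with the equilibrium start, and assume that the allowed jumps span $\R^d$. For almost every realisation of $(\eta_t)_{t\ge0}$, the conditional law of $(n^{-1/2}(X_{nt}-ntv))_{t\ge0}$ converges to that of a Brownian motion with the positive definite covariance $\Sigma$.
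\end{thm}

Following Bolthausen and Sznitman \cite{BS}, we study two walkers $X,X'$ that are conditionally independent given the exclusion process. In this section, $\cO_t$ and the plain filter refer to the observations of both. The proof of Lemma~\ref{l:apriori} does not depend on where the readings take place, so the lemma still applies. For a regular initial law, (M), \eqref{e:cond} and \eqref{e:moments} therefore hold for each walker in this joint filtration. Let $\Pi$ be the orthogonal projection onto a two-dimensional subspace orthogonal to $v$, and let
$$
D_t=\Pi(X_t-X'_t),\qquad\mathbf Y_t=(X_t-tv,\,X'_t-tv).
$$

\begin{lem}\label{l:two}
There exists $c_1\in(0,1/10)$ such that the following holds for every $\eps>0$, $t\ge0$, $\ell\ge1$, every regular initial law and all starting points. One can construct a pair $\mathbf B$ of independent Brownian motions with covariance $\Sigma$, independent of $\cO_t$, such that
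$$
\P\Big[|D_t|\ge\ell^{1/2+\eps}\ \text{ and }\ \sup_{u\le\ell}|\mathbf Y_{t+u}-\mathbf Y_t-\mathbf B_u|>\ell^{1/2-c_1}\Big]\lesssim\ell^{-c_1}.
$$
\end{lem}

\begin{proof}
\emph{Step 1.} We show that under $\ov\P$, the path $(Y_u)_{u\le\ell}$ can be coupled with a Brownian motion within distance $\ell^{1/2-c}$, except with probability $C\ell^{-c}$. We use the following result of \cite{GZ}. If $\xi_1,\ldots,\xi_k$ are i.i.d.\ centred vectors in $\R^d$ with identity covariance, they can be coupled with independent standard Gaussian vectors $g_i$ so that $\E\max_{j\le k}|\sum_{i\le j}(\xi_i-g_i)|^4\le C_d\,k\,\E|\xi_1|^4$.

Split $[0,\ell]$ into $k$ equal blocks, where $k$ is a small power of $\ell$, and remove the first $\ell^{1/4}$ units of time from each. By (M), the remaining increments are within $Ck\ell^{-c}$ of independent ones. We apply the result above to these, after normalisation. By \eqref{e:var} and \eqref{e:moments}, the resulting error in $L^4$, including the gaps and the oscillations within blocks, is $O(\sqrt\ell\,k^{-1/4}+\ell^{1/2-c}+k\ell^{1/4})$. The claim follows from Markov's inequality.

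\medskip

\noindent\emph{Step 2.} After time $t$, let the configuration $\eta_t$ evolve under two independent families of edge clocks. Let $\tilde X$ continue $X$ in the first evolution, and let $\tilde X'$ continue $X'$ in the second. Assume that $|D_t|\ge\ell^{1/2+\eps}$, and consider the hyperplane orthogonal to $D_t$ through $(X_t+X'_t)/2$. We construct the true pair by using the first family on the side of $X_t$, and the second family on the other side.

The true pair agrees with $(\tilde X,\tilde X')$ on $[t,t+\ell]$, unless one of the tokens read by $\tilde X$ or $\tilde X'$ has come within distance $2$ of the hyperplane, or lies beyond it. This happens with probability $O(1/\ell)$. Indeed, the hyperplane is parallel to $v$, so \eqref{e:moments} controls the displacement of the walkers towards it. Each token performs a simple random walk. A union bound controls the tokens starting within distance $\ell^2$ of $X_t$ or $X_t'$, and the others are read with negligible probability. It thus suffices to treat $(\tilde X,\tilde X')$.

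\medskip

\noindent\emph{Step 3.} Condition on $\cO_t$, on the second family of clocks, and on the alarms and auxiliary randomness of $\tilde X'$. Each reading by $\tilde X'$ then reveals one coordinate of $\eta_t$, chosen as a function of the previous readings. Condition also on all these readings up to time $t+\ell$. The law of $\eta_t$ is still strongly Rayleigh. Its function $m$ equals $m_t+w$, where $w$ is a sum of martingale increments of $\ell^1$ norm at most $2$, whose expected number is $O(\ell)$. For $T=\ell^{3/4}$,
$$
\E\|P_Tw\|_2^2\lesssim\ell\,T^{-3/2}=\ell^{-1/8}.
$$
Under this conditioning, $\tilde X$ is a walker started from that law. Apply Lemma~\ref{l:apriori} on $[0,t]$ and on $[t,t+T]$. Except with probability $C\ell^{-1/8}$, the plain filter of $\tilde X$ is in $\cS(1,T^{1/6})$ at time $t+T$.

We apply Theorem~\ref{t:mix} to $\tilde X$, and (M) to $\tilde X'$. Given $\cO_t$, the increments of the two walkers on $[t+2T,t+\ell]$ are thus at expected distance $O(\ell^{-c})$ from two independent copies of $\ov\P$. By \eqref{e:moments}, the interval $[t,t+2T]$ contributes at most $\ell^{2/5}$, except with probability $O(1/\ell)$. We conclude by Step~1.
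\end{proof}

The lemma can be applied to consecutive blocks of length $\ell$. We sample each Brownian piece from the observations up to the end of its block and from independent randomness. The pieces then concatenate to a pair of independent Brownian motions.

\begin{proof}[Proof of Theorem~\ref{t:quenched}]
We decrease $c_1$ if necessary so that $\beta(\ell)\lesssim\ell^{1/2-c_1}$, and we set $\eps=c_1/20$.

\medskip

\noindent\emph{Step 1.} We show that there is an $R_0$ such that for a regular initial law and $|D_0|\ge R_0$,
\begin{equation}\label{e:escape}
\P\big[|D_u|\ge u^{1/2-2\eps}\text{ for all }u\le n\big]\gtrsim(\log n)^{-C}\qquad(n\ge2).
\end{equation}
Let $R$ be large, and let $E\in\cO_t$ be an event on which $|D_t|\ge R$. Consider a non-degenerate planar Brownian motion started at distance at least $R$ from the origin, and run for a time $R^{2+4\eps}$. By the logarithmic formula for hitting probabilities, it avoids the disc of radius $2R^{1-\eps}$ with probability at least $1/3-o(1)$. It ends in the disc of radius $2R^{1+\eps}$ with probability $o(1)$.

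Apply Lemma~\ref{l:two} to $\lceil R^{12\eps}\rceil$ blocks of length $\ell=R^{2-8\eps}$, and note that $\ell^{1/2+\eps}\le R^{1-\eps}$. The errors add up to $o(R^{1-\eps})$, and the probabilities of failure to at most $R^{-c_1}$. Hence
$$
\P\Big[E,\ \inf_{u\le R^{2+4\eps}}|D_{t+u}|\ge R^{1-\eps},\ |D_{t+R^{2+4\eps}}|\ge R^{1+\eps}\Big]\ge\frac{\P[E]}4-R^{-c_1}.
$$
We use this successively with $R_{i+1}=R_i^{1+\eps}$. If $R_0$ is large, the first $i$ steps all succeed with probability at least $4^{-i}/2$. During the step with radius $R_i$, we have $u\le2R_i^{2+4\eps}$, so that $u^{1/2-2\eps}\le R_i^{1-\eps}$. Since $O(\log\log n)$ steps cover $[0,n]$, we obtain \eqref{e:escape}.

\medskip

\noindent\emph{Step 2.} From now on, both walkers start at the origin and $\eta_0$ is in equilibrium. Let $n$ be large and $N=(\log n)^{1/4}$. We say that the walkers \emph{escape} at time $t$ if $|D_{t+u}|\ge(u/2)^{1/2-2\eps}$ for all $u\in[\log n,n]$. We show that if the plain filter is in $\cS(1/4,N)$ at time $t$, then escape has conditional probability at least $n^{-o(1)}$.

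Fix an allowed $z$ with $\Pi z\ne0$. A bounded number of jumps of $X$ by $z$, possibly none, makes $|D|\ge R_0$. We ask that $X$ has exactly that number of alarms and $X'$ has none. We also ask that these alarms be preceded, separated and followed by pauses of length at least $2N^2$, within a fixed total time $CN^2$. This has probability at least $e^{-CN^2}=n^{-o(1)}$. After $N^2$ units of any of these pauses, $\|m\|_2\le1/4+CN^{-1/2}\le1/2$. By Remark~\ref{r:pause}, each alarm then produces the jump $z$ with probability bounded below. The final law is regular, and \eqref{e:escape} proves the claim.

\medskip

\noindent\emph{Step 3.} Let $k=\lceil n^{10\eps}\rceil$ and $\ell=n/k$. Call $i\in\{0,\ldots,k-1\}$ \emph{close} if $|D_{i\ell}|<\ell^{1/2+\eps}$. If the walkers escape at time $i\ell$, then no index larger than $i+2n^{7\eps}$ is close. Hence at most $2n^{7\eps}+1$ close indices correspond to escapes. By Step~2 and \eqref{e:apriori}, with $q$ large,
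\begin{equation}\label{e:close}
\sum_{i<k}\P[i\text{ is close}]\lesssim n^{7\eps+o(1)}+kN^{-q}\lesssim k(\log n)^{-8}.
\end{equation}

Apply Lemma~\ref{l:two} to the $k$ blocks, and let $\mathbf B$ be the resulting pair of Brownian motions. Except with probability $Ck\ell^{-c_1}\lesssim n^{-c}$, the blocks that are not close contribute at most $k\ell^{1/2-c_1}\lesssim n^{1/2-c}$ to $\mathbf Y-\mathbf B$. The conditional means of the increments of $\mathbf Y$ over close blocks contribute at most $Ck\beta(\ell)\lesssim n^{1/2-c}$ in $L^1$. Once centred, the increments of $\mathbf Y$ over close blocks are martingale differences, and so are those of $\mathbf B$. By \eqref{e:moments}, \eqref{e:close} and the Cauchy--Schwarz inequality, their total variance is at most
$$
C\ell\sum_{i<k}\P[i\text{ is close}]^{1/2}\lesssim n(\log n)^{-4}.
$$
The largest oscillation within a block is $O(k^{1/4}\sqrt\ell)$ in $L^4$. By Doob's inequality, we arrive at
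$$
\E\Big[1\wedge n^{-1/2}\sup_{u\le n}|\mathbf Y_u-\mathbf B_u|\Big]\lesssim(\log n)^{-2}.
$$

Let $F$ be a bounded function of the path on a bounded time interval, Lipschitz for the uniform norm, with mean zero under the law of the Brownian motion with covariance $\Sigma$. Writing $Y^{(n)}$ and $Y'^{(n)}$ for the two rescaled paths, we obtain
$$
\E\Big[\E\big[F(Y^{(n)})\,\big|\,(\eta_t)_{t\ge0}\big]^2\Big]=\E\big[F(Y^{(n)})F(Y'^{(n)})\big]=O\big((\log n)^{-2}\big).
$$
This is summable along $n=\lfloor a^j\rfloor$ for every $a>1$. By \cite[Lemma~4.1]{BS}, such summability, together with the annealed invariance principle, implies almost sure convergence of the conditional laws. The argument is the Borel--Cantelli lemma along these sequences, followed by interpolation as $a\downarrow1$.
\end{proof}

\appendix

\section{Strongly Rayleigh measures}

A law on $\{0,1\}^S$, with $S$ finite, is \emph{strongly Rayleigh} if its generating polynomial $g(a)=\E[\prod_{y}a_y^{\eta(y)}]$ does not vanish when all $a_y$ have positive imaginary part. For countable $S$, this is required of all finite marginals. The following statement is taken from \cite[Proposition~3.1 and Theorems~4.1, 4.2 and~5.2]{BBL}; part (2) is due to Br\"and\'en \cite{Bra}.

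\begin{prop}\label{p:SR}
\begin{enumerate}
\item Product laws are strongly Rayleigh. The class is stable under marginals, products, conditioning on the value of a coordinate, and the symmetric exclusion dynamics on a graph of bounded degree.
\item A law on a finite set of sites is strongly Rayleigh if and only if $\partial_yg\,\partial_{y'}g\ge g\,\partial_y\partial_{y'}g$ on $\R^S$ for all $y\ne y'$.
\item A strongly Rayleigh law on a finite set of sites is a marginal of a strongly Rayleigh law whose total number of particles is deterministic.
\end{enumerate}
\end{prop}

We use it through the following consequences.

\begin{lem}
For a strongly Rayleigh law and distinct sites $z,y,y'$, let $\Gamma(z,y)=-\mathrm{Cov}(\eta(z),\eta(y))$, and let $\kappa(z,y,y')$ be the joint third cumulant. Then $\Gamma\ge0$, and
\begin{equation}\label{e:SR}
\sum_{y\ne z}\Gamma(z,y)\le\mathrm{Var}(\eta(z)),\qquad\kappa(z,y,y')^2\le4\,\Gamma(z,y)\,\Gamma(z,y')\,\Gamma(y,y').
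\end{equation}
\end{lem}

\begin{proof}
We may assume that there are finitely many sites. Part (2) at $a=(1,\ldots,1)$ gives $\Gamma\ge0$. When the number of particles is deterministic, the first inequality in \eqref{e:SR} is an equality. The general case follows from part (3) and $\Gamma\ge0$.

For the second inequality, apply part (2) with $a_z$ real and all other variables equal to $1$. This gives
$$
\E[\eta(y)\psi]\,\E[\eta(y')\psi]\ge\E[\psi]\,\E[\eta(y)\eta(y')\psi]
$$
for $\psi=1+(a_z-1)\eta(z)$. By homogeneity and continuity, it holds for every real affine function $\psi$ of $\eta(z)$. Taking $\psi=1+\chi(\eta(z)-\E[\eta(z)])$, we find
$$
\Gamma(y,y')-\chi\,\kappa(z,y,y')+\chi^2\,\Gamma(z,y)\Gamma(z,y')\ge0\qquad\text{for all }\chi\in\R.
$$
The discriminant is therefore non-positive.
\end{proof}

\end{document}
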